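\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Super-Rigidity for Euclidean Buildings and Valued Division Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Margulis Super-Rigidity for actions on arbitrary Euclidean buildings.
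The lattice lies in a higher-rank simple group over any local field, and the building need not be discrete, locally compact or of algebraic origin.
We deduce super-rigidity for representations over division rings with a complete non-archimedean absolute value, of any dimension over their center.
An example shows that the resulting growth dichotomy fails in infinite dimension.
The proof uses root automorphisms of the building at infinity in place of algebraic geometry.
\end{abstract}

\section{Introduction}

This paper concerns the range of targets for which the Super-Rigidity Theorem of Margulis \cite[Chapter VII]{margulis} holds.
Margulis considered algebraic groups over local fields.
Bader and Furman \cite{BF13,BF18} extended the theorem to algebraic groups over all complete valued fields.
For a non-archimedean field, a representation gives an action on a Euclidean building.
Many buildings, however, are not attached to an algebraic group:
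those of $\SL_n$ over a division ring of infinite dimension over its center,
those of quadratic forms in infinitely many variables,
and the exotic buildings of dimension two.
Our main result treats all of them, and it allows any closed convex subset of a building as the target.

\begin{theorem}[Margulis super-rigidity for arbitrary buildings] \label{main}
Let ${\bf T}$ be a connected, simply connected, almost-simple algebraic group of rank at least two over a local field $l$,
and let $\Gamma$ be a lattice in $T={\bf T}(l)$.

Let $X$ be a complete irreducible Euclidean building and $Y\subset X$ a non-empty closed convex subset.
Let $\delta:\Gamma\to\Isom(Y)$ be an action which fixes no point of $\partial Y$.
Then $Y$ has a minimal non-empty closed convex $\Gamma$-invariant subset $Y_0$,
and on every such subset $\delta$ extends to a continuous action $\pi:T\to\Isom(Y_0)$.
Either $Y_0$ is a point, or $l$ is non-archimedean and the orbit maps of $\Gamma$ are quasi-isometric embeddings.
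\end{theorem}

The lattice need not be uniform, $l$ may have any characteristic, and $\Gamma$ is not required to act on $X$ itself.
The closest earlier result is due to Breiner, Dees and Mese \cite{BDM}.
Extending the harmonic map theory of Gromov and Schoen \cite{GS}, they prove a fixed point theorem on arbitrary Euclidean buildings for lattices in real Lie groups, assumed uniform when the rank is at least two.
The substance of Theorem~\ref{main} lies in the non-archimedean case, where unbounded actions exist and a $T$-action has to be constructed.
Extension theorems for CAT(0) targets are known for irreducible lattices in products \cite{monod,GKM,CL},
and for certain non-uniform lattices, such as $\SL_n(\bbZ)$, acting on proper cocompact spaces \cite{CM}.
These results do not cover, for instance, a lattice in $\SL_3({\mathbb Q}_p)$.

Applying Theorem~\ref{main} to spaces of norms, we remove commutativity from the target field.
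A set of matrices is called bounded if its entries are bounded.

\begin{theorem}[Super-Rigidity for arbitrary division rings] \label{skew}
Let $\Gamma<T$ be as in Theorem~\ref{main}.

Let $D$ be a division ring which is complete with respect to a non-archimedean absolute value,
and let $\delta:\Gamma\to\GL_n(D)$ be an irreducible representation.
Then there are closed subgroups $C\lhd L<\GL_n(D)$, with $C$ bounded and $\delta(\Gamma)\subset L$,
and a continuous surjective homomorphism $\bar\pi:T\to L/C$ such that $\bar\pi(\gamma)=\delta(\gamma)C$ for all $\gamma\in\Gamma$.
Moreover, $L$ is the product of $C$ and its centralizer in $L$.
\end{theorem}

There is no density assumption here.
The group $C$ accounts for tensor products with bounded representations.
The proofs in \cite{margulis,BF13} rest on the local closedness of orbits of algebraic actions.
That tool is not available over a general division ring, where the action on quadruples of points of the projective line already involves the conjugation action of $D^\times$ on $D$.

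Our proof follows the outline of Mostow's strong rigidity theorem \cite{mostow}, with Lyapunov directions as in Margulis' original argument.
The ergodic theorem of Karlsson and Margulis \cite{KM}, together with a theorem of Izeki \cite{izeki}, yields almost everywhere defined isometric embeddings of the spherical building of $T$ into $\partial X$.
In dimension at least three $\partial X$ is Moufang, and we show that each root element of $T$ is realized by an isometry of $X$.
The key point is that these isometries preserve $Y_0$.
Dimension two is handled by a direct argument.

The statement one would most like to have is Theorem~\ref{main} for every finite-dimensional CAT(0) space, with $Y_0$ a rescaled copy of the building of $T$.
We do not prove this.
It is related to a nonlinear spectral gap for projective planes suggested by Pansu \cite{pansu}.
We identify $Y_0$ with the building of $T$ only when $X$ has dimension two.
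Without a bound on the dimension, that statement is false.

\begin{theorem} \label{example}
Let $\Gamma<T$ be as in Theorem~\ref{main}, with $l$ non-archimedean.
Then $\Gamma$ acts isometrically on a complete CAT(0) space with empty boundary
in such a way that $d(\gamma y,y)^2$ is comparable, up to additive constants, to the word length of $\gamma$.
\end{theorem}

This action has no fixed point, at finite distance or at infinity, and all its translation lengths vanish.
It does extend to $T$, so it contradicts only the last sentence of Theorem~\ref{main}.

\begin{remark}
If ${\bf T}$ is not simply connected, a subgroup of finite index in $\Gamma$ is the image of a lattice in the simply connected cover.
If $\Gamma$ acts on a reducible building, Theorem~\ref{main} may be applied to each irreducible factor and its stabilizer.
In both cases the extension statement holds for a subgroup of finite index.
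\end{remark}

\section{Euclidean buildings and their boundaries} \label{s:buildings}

All CAT(0) spaces are complete, and \cite{BH} is our reference for them.
The boundary $\partial Y$ carries the angular metric, and two of its points are \emph{antipodal} if their distance is $\pi$.
Closedness and measurability in $\partial Y$ refer to the cone topology.
If $Y$ is separable then $\partial Y$ and $\Isom(Y)$ are Polish.
We often use the following consequence of convexity:
if $W$ is closed and convex, then the distance to $W$ is constant along any line with both ends in $\partial W$.

We need three general results.
A continuous action is \emph{evanescent} if there is an unbounded set on which each compact subset of the group has bounded displacement.

\begin{theorem} \label{cited}
Let $Y$ be a finite-dimensional CAT(0) space.
\begin{enumerate}
\item \cite[Proposition 1.8]{CL}
A group of isometries with no fixed point in $\partial Y$ has a minimal non-empty closed convex invariant subset.
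An evanescent action fixes a point of $Y\cup\partial Y$.
\item \cite[Theorem 9]{monod}
A continuous non-evanescent action of a product $G_1\times G_2$ preserves a non-empty closed convex subset which splits equivariantly as the product of a $G_1$-space and a $G_2$-space.
\item \cite{izeki}
Let a countable group act on $Y$ with no fixed point in $\partial Y$.
Let $\mu$ be a symmetric generating probability measure whose displacement has a finite second moment.
If the $\mu$-random walk has zero rate of escape in $Y$, then the group preserves a flat subspace.
\end{enumerate}
\end{theorem}

Euclidean buildings are taken in the sense of \cite{KL}.
Thus $X$ is a finite-dimensional CAT(0) space in which every ray lies in an apartment.
Its boundary is a spherical building, and each apartment of $\partial X$ bounds a unique apartment of $X$.
We call $X$ irreducible if $\partial X$ is thick and irreducible.

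For the rest of this section $X$ is irreducible, of dimension at least two, and $\partial X$ is Moufang.
By a theorem of Tits the last condition is automatic in dimension at least three \cite{tits74,AB}.
The root groups $R_a$ of $\partial X$ act on $X$ by isometries.
If $a$ is a root in the boundary of an apartment of $X$, then each element of $R_a$ fixes a half-apartment of it with boundary $a$; see \cite{tits86} and \cite[Theorem 4.28]{KW}.

Let $\xi$ be a point of an apartment $\Sigma\subset\partial X$.
We write $N_\xi$ for the group generated by the $R_a$, where $a$ runs over the roots of $\Sigma$ having $\xi$ in their interior.
The following facts are standard \cite[\S6.1]{BT}, \cite[Chapters 7 and 8]{AB}.
The group $N_\xi$ does not depend on $\Sigma$.
It fixes every chamber containing $\xi$, hence a metric neighborhood of $\xi$.
It acts simply transitively on the antipodes of $\xi$.
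Finally, it is the product of these root groups in any order, with unique factorization, and the same holds for the subgroup given by any closed subset of these roots.

\begin{lemma} \label{merge}
Let $r$ be a ray ending at $\xi\in\partial X$.
Every element of $N_\xi$ fixes a subray of $r$.
For every antipode $\xi'$ of $\xi$, some line from $\xi'$ to $\xi$ contains a subray of $r$.
\end{lemma}

\begin{proof}
Choose an apartment containing $r$ and use its boundary to generate $N_\xi$.
Each generator fixes a half-apartment which contains a subray of $r$.
For the second claim, extend $r$ to a line and move the other end of this line to $\xi'$ by an element of $N_\xi$.
\end{proof}

\begin{lemma} \label{hemisphere}
Let $E$ be a closed hemisphere of an isometrically embedded sphere in $\partial X$, and let $\xi$ be an interior point of $E$.
If $\tau\in N_\xi$ fixes $E$ pointwise, then $\tau\in N_\zeta$ for every interior point $\zeta$ of $E$.
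\end{lemma}

\begin{proof}
The sphere lies in an apartment $\Sigma$ \cite[\S3.9]{KL}.
For $\zeta\in E$ write $\tau=\tau_1\tau_2$, where $\tau_2$ is a product over roots containing $\zeta$ and $\tau_1$ is a product over the remaining ones.
Then $\tau_1$ fixes $\zeta$ and belongs to $N_{-\zeta}$, where $-\zeta$ is the antipode of $\zeta$ in $\Sigma$.
Hence $\tau_1=1$.
By unique factorization, the non-trivial factors of $\tau$, in a fixed order, occur only at roots containing all of $E$.
The linear form defining such a root is non-negative on $E$ and positive at $\xi$.
It is therefore positive on the interior of $E$.
\end{proof}

The next proposition realizes root automorphisms of an embedded building.
The last part of its proof is a variant of the rigidity theorem \cite[4.1.1]{tits74}.

\begin{prop} \label{realize}
Let $\Delta'$ be a thick spherical building, $A$ an apartment of $\Delta'$ and $E\subset A$ a root.
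Let $u$ be an automorphism of $\Delta'$ fixing $E$ and a neighborhood of each interior point of $E$.
Let $\eta$ be an interior point of a chamber $c\subset E$ which has no panel on the boundary of $E$.
Then for every isometric embedding $\iota:\Delta'\to\partial X$ there is $\tau\in N_{\iota(\eta)}$ with $\tau\circ\iota=\iota\circ u$.
\end{prop}

\begin{proof}
Let $-\eta$ be the antipode of $\eta$ in $A$.
Let $\tau\in N_{\iota(\eta)}$ be the element taking $\iota(-\eta)$ to $\iota(u(-\eta))$,
and let $\cS\subset\Delta'$ be the set on which $\tau\iota$ and $\iota u$ agree.
Both maps are isometric embeddings into a CAT(1) space, so $\cS$ contains the segment between any two of its points at distance less than $\pi$.
Consequently:
\begin{itemize}
\item[$(*)$] if $\cS$ contains a neighborhood of $\zeta$ and an antipode $\zeta'$ of $\zeta$, then it contains every apartment through $\zeta$ and $\zeta'$.
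\end{itemize}
Applying $(*)$ to $\eta$ and $-\eta$ gives $A\subset\cS$, so $\tau$ fixes $\iota(E)$.
By Lemma~\ref{hemisphere}, $\cS$ contains a neighborhood of each interior point of $E$.

Call a chamber \emph{full} if it lies in $\cS$ together with all chambers adjacent to it.
Applying $(*)$ to interior points of panels, we see that $c$ is full,
and that a chamber in $\cS$ which is opposite to a full chamber is itself full.

Suppose $c_1$ is full and has an opposite chamber $d_1$ in $\cS$, and let $c_2$ be adjacent to $c_1$.
Then $d_1$ is full.
Among the chambers through the panel of $d_1$ opposite to $c_1\cap c_2$, only one fails to be opposite to $c_1$, and only one fails to be opposite to $c_2$.
By thickness some chamber $d_2$ through this panel is opposite to both.
It lies in $\cS$, so it is full, and hence so is $c_2$.
By induction along galleries starting at $c$, we get $\cS=\Delta'$.
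\end{proof}

\section{Measurable boundary maps} \label{s:boundary}

The data for this section are
\begin{itemize}
\item a lattice $\Gamma<T$ as in Theorem~\ref{main}, and the invariant probability measure $m$ on $\Gamma\backslash T$,
\item a separable finite-dimensional CAT(0) space $Y$ with a base point $y_0$,
\item an isometric action $\delta$ of $\Gamma$ on $Y$.
\end{itemize}
Fix a point $o$ in the symmetric space or building of $T$, and put $|h|=d(ho,o)$.
We use the following facts, for which see \cite{margulis}.
The group $T$ is generated by its root groups.
Both $T$ and $\Gamma$ have property (T), so $\Gamma$ is finitely generated.
Every non-compact closed subgroup of $T$ acts ergodically on $\Gamma\backslash T$.
In addition, the word length on $\Gamma$ is comparable to $|\cdot|$ up to additive constants \cite{LMR}.

Let $\hgt(g)=d(go,\Gamma o)$.
Choose a Borel $\Gamma$-equivariant map $\kappa:T\to\Gamma$ with $d(go,\kappa(g)o)=\hgt(g)$, and put $f(g)=\delta(\kappa(g))y_0$.
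Then $f$ is equivariant, and for some constant $C_0$
\begin{equation} \label{lip}
d(f(g),f(gh))\le C_0(1+\hgt(g)+|h|).
\end{equation}

The following lemma is a form of the discretization procedure of Furstenberg and Lyons--Sullivan \cite{LS}, obtained by the usual splitting construction for Markov chains.

\begin{lemma} \label{renewal}
There is a random walk $w_n=w_0h_1\cdots h_n$ on $T$, with $w_0$ distributed by $m$ on a fundamental domain and with compactly supported increments, which has the following property.
There are a relatively compact set $O\subset T$, random times $0<t_0<t_1<\cdots$ and elements $\gamma_i\in\Gamma$ with $w_{t_i}\in\gamma_iO$, such that:
\begin{enumerate}
\item the pairs $(t_{i+1}-t_i,\gamma_i^{-1}\gamma_{i+1})$ are independent and identically distributed, and $t_0$ and $t_1-t_0$ have exponential tails;
\item the law $\mu$ of $\gamma_0^{-1}\gamma_1$ is symmetric, generates $\Gamma$ and has an exponential moment;
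\item the probability that $n\ge1$ is one of the $t_i$ is a positive constant.
\end{enumerate}
In particular $\hgt$ is $m$-integrable.
\end{lemma}

\begin{proof}
Let $O$ be a small identity neighborhood whose left $\Gamma$-translates are disjoint.
Let the increments have a bounded symmetric density $\nu$ of compact support, with $\nu\ge\theta>0$ on a generating set containing $O^{-1}O$.
The kernel $p(g,g')=\nu(g^{-1}g')$ dominates the kernel $p_0$ which equals $\theta$ if $g,g'$ lie in the same translate of $O$, and equals $0$ otherwise.
Mark each step independently with probability $p_0/p$, and let the $t_i$ be the marked times.
After a marked step the position is uniform in some $\gamma_iO$ and, given $\gamma_i$, independent of the past.
This gives the independence in (1).
Stationarity of $m$ gives (3).

Let $P,P_0$ be the associated operators.
On $L^2(m)$ we have $P_0F=\theta\langle F,1_O\rangle1_O$, and property (T) gives
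$\langle PF,F\rangle\le\|F\|^2-\epsilon\|F-\int F\|^2$.
So the spectrum of $P-P_0$ is bounded above by a number less than $1$.
Its kernel is symmetric and non-negative, hence $\|P-P_0\|<1$.
This gives the exponential tails.

Computing on $T$, we have
\[ \mu(\gamma)=\theta\sum_{k\ge0}\langle(P-P_0)^k1_{\gamma O},1_O\rangle, \]
which is symmetric in $\gamma$.
The walk has a positive probability of a marked step in any given translate of $O$, so $\mu$ generates $\Gamma$.
Finally, $|\gamma_0^{-1}\gamma_1|$ and $\hgt(w_0)$ are bounded by multiples of $t_1-t_0$ and $t_0$ respectively.
\end{proof}

By \eqref{lip} and the lemma, the function
\[ \Phi(h)=\int d(f(g),f(gh))\,dm(g) \]
is finite, subadditive, invariant under inversion and bounded on compact sets.

Let $S<T$ be a maximal split torus, $V_\bbZ$ its lattice of cocharacters, and $V=V_\bbZ\otimes\bbR$.
Give $V$ a scalar product invariant under the Weyl group.
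Fix $\varpi\in l$ with $0<|\varpi|<1$, a uniformizer if $l$ is non-archimedean, and put $a_v=v(\varpi^{-1})$ for $v\in V_\bbZ$.
Let $\Delta$ be the spherical building of $T$.
We identify the apartment $A$ of $S$ with the unit sphere of $V$, and write $[v]$ for the direction of $v$.
If $|v|=|v'|$, then $h[v]=h'[v']$ exactly when the sequence $a_v^{-n}h^{-1}h'a_{v'}^n$ is bounded.
The root group $U_\alpha<T$ fixes the root $\{\alpha\ge0\}\subset A$ and a neighborhood of each of its interior points.

\begin{prop} \label{embedding}
There is $\lambda\ge0$ such that $\Phi(a_v^n)/n\to\lambda|v|$ for all $v\in V_\bbZ$.
If $\lambda>0$, there are isometric embeddings $j_g:A\to\partial Y$, defined for a.e.\ $g\in T$ and measurable in $g$, such that:
\begin{enumerate}
\item $j_{\gamma g}=\delta(\gamma)j_g$ for $\gamma\in\Gamma$;
\item for $0\ne v\in V_\bbZ$, the sequence $f(ga_v^n)$ stays within $o(n)$ of a ray of speed $\lambda|v|$ ending at $j_g[v]$;
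\item for every countable $\Xi\subset T$ and a.e.\ $g$, the formula $\iota_g(h\eta)=j_{gh}(\eta)$, for $h\in\Xi$ and $\eta\in A$, defines an isometric embedding of $\Xi A\subset\Delta$ into $\partial Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\ell(v)=\lim\Phi(a_v^n)/n$.
For $v\ne0$ the element $a_v$ acts ergodically.
By Kingman's theorem and \cite[Theorem 2.1]{KM}, for a.e.\ $g$ the sequence $f(ga_v^n)$ stays within $o(n)$ of a ray of speed $\ell(v)$, which is constant if $\ell(v)=0$.
This ray defines a point $J_g(v)$ of the Euclidean cone over $\partial Y$, and we let $J_g(0)$ be the apex.
Invariance of $m$ gives, almost everywhere,
\[ d(J_g(v),J_g(w))=\lim_n\tfrac1n\,d(f(ga_v^n),f(ga_w^n))=\ell(v-w). \]
The cone is CAT(0), so the quadrilateral inequality for $0,v,v+w,w$ gives
\[ \ell(v+w)^2+\ell(v-w)^2\le2\ell(v)^2+2\ell(w)^2. \]
Replacing $v,w$ by $v+w,v-w$ gives the reverse inequality.
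Thus $\ell^2$ is a quadratic form.
It is invariant under the Weyl group, which acts irreducibly, so $\ell=\lambda|\cdot|$.
If $\lambda>0$, the map $[v]\mapsto J_g(v)/\ell(v)$ is isometric on a dense subset of $A$.
It extends to a map $j_g$ satisfying (1) and (2).

Suppose $h[v]=h'[v']$ with $|v|=|v'|$.
Then
\[ \int d(f(gha_v^n),f(gh'a_{v'}^n))\,dm=\Phi(a_v^{-n}h^{-1}h'a_{v'}^n) \]
is bounded in $n$, so $j_{gh}[v]=j_{gh'}[v']$ almost everywhere.
Rational points are dense in the intersection of two apartments.
Hence $\iota_g$ is well defined on any countable union of apartments, for a.e.\ $g$.
Adding, for each pair of rational points of $\Xi A$, an apartment containing both, we see that $\iota_g$ is isometric.
\end{proof}

\begin{prop} \label{positive}
If $\Gamma$ fixes no point of $Y\cup\partial Y$, then $\lambda>0$.
\end{prop}

\begin{proof}
Assume $\lambda=0$.
By subadditivity $\Phi(a_v)=o(|v|)$, and by the Cartan decomposition $\Phi(h)=o(|h|)$.
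For the walk of Lemma~\ref{renewal}, the expectation of $d(f(w_0),f(w_n))$ is that of $\Phi(h_1\cdots h_n)$, so it is $o(n)$.
Let $\rho$ be the rate of escape of the $\mu$-random walk in $Y$, and let $\bar t$ be the mean of $t_1-t_0$.
Almost surely
\[ d(f(w_0),f(w_{t_i}))/t_i\longrightarrow\rho/\bar t. \]
Together with Lemma~\ref{renewal}(3) this forces $\rho=0$.
By Theorem~\ref{cited}(3), $\Gamma$ preserves a flat.
By property (T) it fixes a point of this flat, a contradiction.
\end{proof}

Let $v_0$ be the sum of the positive coroots and put $\cF=T[v_0]\subset\Delta$, with its invariant measure class.
This set has one point in the interior of each chamber, and it is closed under taking antipodes.
Assume $\lambda>0$.
By Proposition~\ref{embedding}(3), the map $g\mapsto j_g[v_0]$ is essentially invariant under the stabilizer of $[v_0]$.
It therefore descends to a measurable $\Gamma$-equivariant map
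\begin{equation} \label{phi}
\phi:\cF\to\partial Y,\qquad \phi(g\eta)=\iota_g(\eta)\quad\text{for each $\eta\in\cF$ and a.e.\ $g$.}
\end{equation}
The antipodal pairs form a conull $T$-orbit in $\cF\times\cF$.
Hence $\phi(\eta)$ and $\phi(\eta')$ are antipodal for a.e.\ $(\eta,\eta')$.

\section{Super-Rigidity in dimension two} \label{s:two}

Here $\partial X$ need not be Moufang, and we build the extension directly.
We keep the notation of \S\ref{s:boundary}.

\begin{theorem} \label{two}
Suppose $Y$ is a closed convex subset of a two-dimensional Euclidean building $X$, and $\lambda>0$.
Then $l$ is non-archimedean, and the Bruhat--Tits building of $T$, with its metric scaled by $\lambda$, embeds isometrically and $\Gamma$-equivariantly into $Y$.
\end{theorem}

\begin{proof}
The sphere $j_g(A)$ lies in a one-dimensional building.
So $T$ has rank two and $j_g(A)$ bounds a unique apartment $F_g$ of $X$.
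The distance to $Y$ is constant on $F_g$, and the projection of $F_g$ to $Y$ is a flat with the same boundary.
Hence $F_g\subset Y$.
Let $x+_gv$ denote the translate of $x\in F_g$ by $\lambda|v|$ towards $j_g[v]$.
Below, each identity holds for a.e.\ $g$ once the other group elements in it are fixed.
All objects are cut out by Borel conditions, so they depend measurably on $g$.

For $1\ne u\in U_\alpha$, the boundaries of $F_g$ and $F_{gu}$ meet exactly in $j_g\{\alpha\ge0\}$.
The lines parallel to the direction $\ker\alpha$ fill out the product of $\bbR$ and a tree,
and the two flats correspond to lines of this tree with one common end.
So $F_g\cap F_{gu}$ is a half-plane.
Fix non-trivial elements $u_1,u_2$ in the root groups of the simple roots $\alpha_1,\alpha_2$.
Let $\psi(g)\in F_g$ be the point where the boundaries of the two corresponding half-planes cross.
Then $\psi$ is $\Gamma$-equivariant.
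Define $\Gamma$-invariant functions $e_u$ and $\beta(n,\cdot)$, for $n\in N_T(S)$, by
\[ F_g\cap F_{gu}=\{\psi(g)+_gv:\alpha(v)\ge e_u(g)\},\qquad \psi(gn)=\psi(g)+_g\beta(n,g). \]
We first show that these functions are constant.

For $z\in Z_T(S)$ we have
\begin{equation} \label{conj}
e_{zuz^{-1}}(g)=e_u(gz)+\alpha(\beta(z,g)).
\end{equation}
Take $z=a_v$ with $0\ne v\in\ker\alpha_i$, so that $z$ commutes with $U_{\alpha_i}$.
Since $e_{u_i}=0$, we get $\alpha_i(\beta(z,g))=0$.
Then \eqref{conj} and ergodicity show that $e_u$ is constant for every $u\in U_{\alpha_i}$.
Applying \eqref{conj} to $u_1,u_2$ and an arbitrary $z$, we see that $\beta(z,g)=\beta(z)$ is constant.
It is a measurable, hence continuous, homomorphism on $Z_T(S)$.

The distance $d(\psi(ga_v^n),f(ga_v^n))$ has a law independent of $n$.
So Proposition~\ref{embedding}(2) gives $\beta(a_v)=v$.
Now \eqref{conj}, with $z=a_v$ and $v\in\ker\alpha$, shows that $e_u$ is constant for every root $\alpha$.
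Likewise each $\beta(n,\cdot)$ is invariant under the elements $a_v$, hence constant.
We obtain an affine action of $N_T(S)$ on $V$, given by $n\cdot x=\beta(n)+nx$, such that
\begin{equation} \label{rel1}
\psi(gn)+_{gn}x=\psi(g)+_g(n\cdot x).
\end{equation}

On $F_g\cap F_{gu}$ the coordinates coming from $g$ and from $gu$ differ by a vector $t(u,g)\in V$.
It is invariant under $a_v$ for $v\in\ker\alpha$, hence independent of $g$.
Thus $t$ is a continuous homomorphism $U_\alpha\to V$, and it is invariant under conjugation by $S$.
Since $S$ contracts $U_\alpha$, we have $t=0$.
Therefore
\begin{equation} \label{rel2}
\psi(gu)+_{gu}x=\psi(g)+_gx\quad\text{if and only if}\quad\alpha(x)\ge e_u.
\end{equation}
In particular $e_{u^k}\le e_u$ whenever $u^k\ne1$.
Suppose $l$ is archimedean, and take $\alpha$ such that $2\alpha$ is not a root.
Then $u^k=zuz^{-1}$ for some $z\in S$ with $\alpha(z)=k$, and \eqref{conj} gives $e_{u^k}\to\infty$.
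So $l$ is non-archimedean.

Write $n_u=u'uu''$ for the element of $N_T(S)$ with $u',u''\in U_{-\alpha}$.
The flats $F_g$, $F_{gu'}$ and $F_{gu'u}$ correspond to the three sides of an ideal triangle in a tree.
They therefore share a line, which bounds each of the three pairwise intersections.
By \eqref{rel2}, a point of this line has the same coordinate $x$ with respect to $g$, $gu'$, $gu'u$ and $gn_u$, and $\alpha(x)=e_u$.
By \eqref{rel1}, $n_u\cdot x=x$.
So $\{\alpha=e_u\}$ is the wall of the reflection $n_u$.

Consequently $V$, with our action of $N_T(S)$, is the standard affine apartment of $T$.
Moreover \eqref{rel1} and \eqref{rel2} are the relations defining the building $B$ of $T$ as a quotient of $T\times V$ \cite[\S7.4]{BT}.
For $p\in B$ represented by $(h,x)$, the point $\Psi_g(p)=\psi(gh)+_{gh}x$ is thus well defined for a.e.\ $g$, and $\Psi_{gh}(p)=\Psi_g(hp)$.
Any two points of $B$ lie in an apartment, so $d(\Psi_g(p),\Psi_g(p'))=\lambda d(p,p')$ almost everywhere.
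Stabilizers of points of $B$ are open in $T$.
Hence there is a map $\Psi:B\to Y$ with $\Psi_g(p)=\Psi(gp)$ for each $p$ and a.e.\ $g$.
It is $\Gamma$-equivariant and multiplies all distances by $\lambda$.
\end{proof}

\section{Super-Rigidity for Moufang buildings} \label{s:moufang}

In this section we are given
\begin{itemize}
\item an irreducible Euclidean building $X$ of dimension at least two whose boundary is Moufang,
\item a closed convex subset $Y\subset X$ with more than one point,
\item a minimal action $\delta$ of $\Gamma$ on $Y$ with no fixed point in $\partial Y$.
\end{itemize}
Being the closed convex hull of an orbit, $Y$ is separable.
By Proposition~\ref{positive} we have $\lambda>0$, so the map $\phi$ of \eqref{phi} is defined.
Let $Z\subset\partial Y$ be its essential image.
We call $\xi\in Z$ \emph{good} if it is antipodal to $\phi(\eta)$ for a.e.\ $\eta$.
By Fubini's theorem, almost every value of $\phi$ is good.

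\begin{prop} \label{roots}
Let $u$ be an element of a root group $U_\alpha$.
For a.e.\ $g\in T$ there are a good point $\xi$ and an element $\tau\in N_\xi$ such that
$\tau\phi(\eta)=\phi(gug^{-1}\eta)$ for a.e.\ $\eta\in\cF$.
\end{prop}

\begin{proof}
Fix a probability measure on $\cF$ in the invariant class, and draw independent points $\eta_1,\eta_2,\dots$ from it.
For each $g$, the pairs $(\phi(g\eta_i),\phi(gu\eta_i))$ are almost surely dense in the essential image of the map $\eta\mapsto(\phi(g\eta),\phi(gu\eta))$.
This event is jointly measurable in $g$ and the sequence.
By Fubini's theorem we may fix a sequence for which it holds for a.e.\ $g$.

Choose a countable subfield $l_0\subset l$ over which ${\bf T}$ and $S$ are defined and $S$ is split.
Take it so large that $u\in{\bf T}(l_0)$ and that all the $\eta_i$ lie in $\Delta'={\bf T}(l_0)A$.
Then $\Delta'$ is a thick $u$-invariant subbuilding of $\Delta$.
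For a.e.\ $g$ the map $\iota_g$ is isometric on $\Delta'$ and satisfies \eqref{phi} on the countable set $\cF\cap\Delta'$.

The root system is irreducible of rank at least two.
Hence some chamber in $\{\alpha\ge0\}$ has no panel on the wall of $\alpha$.
Let $\eta$ be its point in $\cF$.
The point $\xi=\iota_g(\eta)=\phi(g\eta)$ is good for a.e.\ $g$.
Proposition~\ref{realize} gives $\tau\in N_\xi$ with $\tau\phi(g\eta_i)=\phi(gu\eta_i)$ for all $i$.
The graph of $\tau$ on $\partial X$ is closed, so it contains the essential image considered above.
This is the assertion.
\end{proof}

These isometries are defined on $X$, where $\Gamma$ need not act.
The following lemma will show that they preserve $Y$.

\begin{lemma} \label{propagate}
Let $\xi$ be good, and let $W\subset X$ be closed and convex with $Z\subset\partial W$.
If $W$ contains every line of $Y$ joining $\xi$ to a point of $Z$, then $Y\subset W$.
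\end{lemma}

\begin{proof}
By Lemma~\ref{merge}, any two antipodal points of $\partial Y$ are joined by a line sharing a ray with $Y$.
Such a line lies in $Y$, since its distance to $Y$ is constant.

Consider the closed convex subsets of $Y$ which contain, for a.e.\ $(\eta,\eta')$, all lines of $Y$ joining $\phi(\eta)$ to $\phi(\eta')$.
These sets are non-empty, and their family is $\Gamma$-invariant and closed under countable intersections.
As $Y$ is second countable, the family has a least element.
This element is $\Gamma$-invariant, so it equals $Y$ by minimality.
It now suffices to show that $W\cap Y$ belongs to the family.

For a.e.\ $(\eta,\eta')$ the point $\zeta=\phi(\eta)\in Z$ is antipodal to $\xi$, and $\phi(\eta')\in Z$.
Let $L'\subset Y$ be a line from $\phi(\eta')$ to $\zeta$.
By Lemma~\ref{merge}, some line $L$ from $\xi$ to $\zeta$ shares a ray with $L'$.
Then $L\subset Y$, so $L\subset W$.
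The distance to $W$ is constant on $L'$ and vanishes on a ray.
Hence $L'\subset W$.
\end{proof}

Let $K$ be the group of isometries of $Y$ which fix $Z$ pointwise.

\begin{lemma} \label{preserve}
Let $\xi$ be good and let $\tau\in N_\xi$ preserve $Z$.
Then $\tau Y=Y$, and $\tau|_Y$ commutes with $K$.
\end{lemma}

\begin{proof}
Let $L\subset Y$ be a line joining a point of $Z$ to $\xi$.
By Lemma~\ref{merge}, $\tau L$ shares a ray with $L$.
Its ends lie in $Z$, so $\tau L\subset Y$.
Lemma~\ref{propagate} with $W=\tau^{-1}Y$ gives $\tau Y\subset Y$.
The same argument applies to $\tau^{-1}$.

Let $k\in K$.
The commutator $[k,\tau]\in\Isom(Y)$ fixes $Z$ pointwise, and it fixes a subray of every ray of $Y$ ending at $\xi$.
It therefore fixes pointwise every line $L$ as above.
Let $W$ be its fixed point set.
Then $\partial W$ is closed and contains almost every value of $\phi$, so it contains $Z$.
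By Lemma~\ref{propagate}, $W=Y$.
\end{proof}

\begin{theorem} \label{moufang}
The action $\delta$ extends to a continuous action $\pi$ of $T$ on $Y$.
For $u$, $g$ and $\tau$ as in Proposition~\ref{roots}, we have $\pi(gug^{-1})=\tau|_Y$.
\end{theorem}

\begin{proof}
Consider
\[ \cG=\{(h,\tau)\in T\times\Isom(Y):\tau\circ\phi=\phi\circ h\ \text{a.e.}\}. \]
This is a closed subgroup, because translation is continuous for convergence in measure.
It contains the graph of $\delta$, and its intersection with $\Isom(Y)$ is $K$.
Let $\cH$ be the centralizer of $K$ in $\cG$, and let $T'$ be its projection to $T$.
Then $T'$ is an analytic subgroup.

By Proposition~\ref{roots} and Lemma~\ref{preserve}, for each root element $u$ we have $(gug^{-1},\tau|_Y)\in\cH$ for a.e.\ $g$.
Root elements generate $T$.
So for each $h\in T$ we have $ghg^{-1}\in T'$ for a.e.\ $g$.
By Fubini's theorem $T'$ is conull, hence $T'=T$.
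It follows that $\cG=K\cH$.

Suppose $(1,\tau)\in\cH$.
Then $\tau$ commutes with $K$ and, being in $K$, with $\cH$.
So it commutes with $\delta(\Gamma)$.
Its displacement function is convex and $\Gamma$-invariant, hence constant by minimality.
If this constant were positive, the attracting point of $\tau$ in $\partial Y$ would be fixed by $\Gamma$.
Thus $\tau=1$.
So $\cH$ is the graph of a homomorphism $\pi:T\to\Isom(Y)$, which is continuous by the closed graph theorem for Polish groups.

Write $\delta(\gamma)=c(\gamma)\pi(\gamma)$.
Then $c:\Gamma\to K$ is a homomorphism commuting with $\pi(T)$, and it remains to show that $c$ is trivial.
The action $\delta$ is not evanescent, by Theorem~\ref{cited}(1).
Hence neither is the action of $\Gamma\times T$ through $(c,\pi)$.
By Theorem~\ref{cited}(2) and minimality, $Y=Y_1\times Y_2$, where $c$ acts only on $Y_1$ and $\pi$ acts only on $Y_2$.

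Suppose $Y_1$ is not a point.
Then $\Gamma$ fixes no point of $Y_1\cup\partial Y_1$.
By Proposition~\ref{positive} this action has its own boundary map $\phi_1:\cF\to\partial Y_1$.
By Proposition~\ref{embedding}(2), $\phi_1$ is the $Y_1$-component of $\phi$.
Since $\phi\circ h=\pi(h)\circ\phi$ a.e., we get $\phi_1\circ h=\phi_1$ a.e., for every $h\in T$.
So $\phi_1$ is essentially constant, and its value is fixed by $\Gamma$.
This contradiction shows that $c$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A minimal subset $Y_0$ exists by Theorem~\ref{cited}(1).
Assume it is not a point, and apply \S\ref{s:boundary} to it.
By Proposition~\ref{positive} we have $\lambda>0$.
So $\partial X$ contains a circle, and $X$ has dimension at least two.
In dimension two, Theorem~\ref{two} and minimality identify $Y_0$ with the rescaled building of $T$, and all assertions follow.
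In higher dimension, Theorem~\ref{moufang} gives the extension $\pi$.

The function $d(f(g),\pi(g)y_0)$ is $\Gamma$-invariant.
Comparing the two maps along $ga_v^n$, we get $d(\pi(a_v^n)y_0,y_0)/n\to\lambda|v|$.
By subadditivity $d(\pi(a_v)y_0,y_0)\ge\lambda|v|$.
By the Cartan decomposition and \cite{LMR}, the orbit maps of $T$ and of $\Gamma$ are quasi-isometric embeddings.

Finally, by Theorem~\ref{moufang} and Lemma~\ref{merge}, some non-trivial unipotent element of $T$ fixes a point of $Y_0$.
It therefore generates a relatively compact subgroup of $T$, which is impossible if $l$ is archimedean.
\end{proof}

\section{Super-Rigidity over division rings} \label{s:skew}

\begin{proof}[Proof of Theorem~\ref{skew}]
We may replace $D$ by the closure of the division ring generated by the entries of $\delta(\Gamma)$, and so assume that $D$ is separable.
Let $G<\GL_n(D)$ consist of the matrices whose Dieudonn\'e determinant has absolute value $1$.
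This is a Polish group, and it contains $\delta(\Gamma)$ by property (T).
If $\delta(\Gamma)$ is bounded we take its closure for both $L$ and $C$.
Assume from now on that it is unbounded, so that $n\ge2$.

Embed $D$ in a spherically complete valued division ring $\hat D$, for example a metric ultrapower.
Let $X$ be the building of homothety classes of diagonalizable ultrametric norms on $\hat D^n$.
It is complete, and $\partial X$ is the flag complex of $\hat D^n$; see \cite[\S7.5 and \S10.2]{BT} and \cite{MSSS}.
The groups $N_\xi$ are the unipotent radicals of the stabilizers of flags.

Let $Y\subset X$ be the closure of the union of the apartments given by bases of $D^n$.
It is convex, and $G$ acts on it continuously with bounded stabilizers.
A point of $\partial Y$ is a limit of weighted flags defined over $D$.
As $D$ is complete, it is itself defined over $D$.
Since $\delta$ is irreducible, $\Gamma$ fixes no point of $\partial Y$.

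Let $Y_0\subset Y$ be minimal.
It is not a point, as $\delta(\Gamma)$ is unbounded.
By Theorem~\ref{main} the action on $Y_0$ extends to a metrically proper action $\pi$ of $T$.
In particular $\pi(T)$ is closed in $\Isom(Y_0)$.
As in the proof of that theorem $X$ is not a tree, so $n\ge3$ and $\pi$ may be taken from Theorem~\ref{moufang}.
Put
\[ L=\{x\in G: xY_0=Y_0,\ x|_{Y_0}\in\pi(T)\},\qquad C=\{x\in L: x|_{Y_0}=1\}. \]
These are closed subgroups, $C$ is bounded and normal in $L$, and $\delta(\Gamma)\subset L$.
Let $H$ be the centralizer of $C$ in $L$.

Consider an element $\tau\in N_\xi$ given by Proposition~\ref{roots}.
It carries some antipode $\xi'\in Z$ of $\xi$ to a point of $Z$, and it is the only element of $N_\xi$ with this effect on $\xi'$.
The points $\xi$, $\xi'$ and $\tau\xi'$ are defined over $D$ and are fixed by $C$.
By uniqueness, $\tau$ is a unipotent matrix over $D$ commuting with $C$.
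By Theorem~\ref{moufang}, $\tau\in H$ and $\tau|_{Y_0}=\pi(gug^{-1})$.

The elements $h\in T$ for which $\pi(h)$ is induced by an element of $H$ form an analytic subgroup.
It contains almost every conjugate of each root element.
As in the proof of Theorem~\ref{moufang}, it is all of $T$.
So $L=HC$, and restriction to $Y_0$ is a continuous bijective homomorphism $L/C\to\pi(T)$ of Polish groups.
Its inverse is continuous, and composing this inverse with $\pi$ gives $\bar\pi$.
\end{proof}

\section{An infinite-dimensional example} \label{s:example}

Our example is an orthoscheme complex in the sense of Brady and McCammond \cite{BM}.
We rely on the following results of Chalopin, Chepoi, Hirai and Osajda \cite[Chapter 7]{CCHO}.
The orthoscheme complex of a modular lattice of finite rank is CAT(0).
Any two of its points lie in the complex of a distributive sublattice of the same rank.
This subcomplex is convex, and it is isometric to the order polytope of the join-irreducible elements of the sublattice.

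\begin{proof}[Proof of Theorem~\ref{example}]
Embed ${\bf T}$ in $\SL_n$ over $l$.
Let $\mathcal L$ be the modular lattice of compact open submodules of $l^n$ over the valuation ring.
Fix $\Lambda_0\in\mathcal L$, and let $v(\Lambda)$ be the logarithm of the Haar measure of $\Lambda$, to the base the order of the residue field.
Then $\mathcal L$ is an increasing union of intervals of finite rank, and $v$ is a rank function on each of them, up to an additive constant.

A point of the order complex of $\mathcal L$ is a non-increasing step function $t\mapsto x_t$ from $(0,1)$ to $\mathcal L$.
In an order polytope, its coordinate at a join-irreducible element $j$ is the measure of $\{t:j\subset x_t\}$.
So the orthoscheme metric of any interval is given by
\[ d(x,z)^2=\iint\big(v(x_s\cap x_t)+v(z_s\cap z_t)-2v(x_s\cap z_t)\big)\,ds\,dt. \]
This formula does not depend on the interval.
Hence the union of these complexes has a CAT(0) completion $Y$, on which $T$ acts by isometries.

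For $g\in T$, the number $d(g\Lambda_0,\Lambda_0)^2$ is the sum of the absolute values of the exponents of the elementary divisors of $g$.
By the Cartan decomposition it is comparable to $|g|$, up to additive constants.
By \cite{LMR} the growth statement follows.

It remains to show that $\partial Y$ is empty.
Put
\[ \langle x,z\rangle=\tfrac12\big(d(x,\Lambda_0)^2+d(z,\Lambda_0)^2-d(x,z)^2\big). \]
For points of the complex this equals
\[ \iint\big(v(x_s\cap z_t)-v(\Lambda_0\cap z_t)-v(x_s\cap\Lambda_0)+v(\Lambda_0)\big)\,ds\,dt. \]
The integrand vanishes when $z_t=\Lambda_0$, and it is bounded by a constant $C(x)$ independent of $z$.
Suppose $z$ lies at fraction $\theta<1/2$ of a segment of the complex starting at $\Lambda_0$.
In an order polytope containing the segment, the coordinates of $z$ are within $\theta$ of those of $\Lambda_0$.
Thus $z_t=\Lambda_0$ for $\theta<t<1-\theta$, and $|\langle x,z\rangle|\le2\theta C(x)$.

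If $r$ were a ray from $\Lambda_0$ in $Y$, then $r(1)$ would be a limit of such points $z$ with $\theta\to0$.
We would get $\langle x,r(1)\rangle=0$ for all $x$ in the complex, and by density $\langle r(1),r(1)\rangle=0$.
But the latter number is $1$.
\end{proof}

\end{document}
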